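\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lap}{(-\Delta)^\gamma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\tdv}{\widetilde{\dv}\,}

\title[Dissipative Leray--Hopf solutions in the optimal H\"older range]{Dissipative Leray--Hopf solutions of the fractional Navier--Stokes equations in the optimal H\"older range}
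\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the unforced Navier--Stokes equations with dissipation $\lap$ on the torus of dimension $d\ge2$. For every $\gamma<1/2$ and every $\beta<\min\{1/3,1-2\gamma\}$ we find a dense set of initial data, each admitting infinitely many Leray--Hopf solutions which, on an initial time interval, are of class $C^\beta_{x,t}$ and have strictly decreasing total energy. The rate of anomalous dissipation can be prescribed. The range is optimal, except possibly for the endpoint $\beta=1/3$, and it extends a theorem of De Rosa for $\gamma<1/3$. The proof is a convex integration scheme in which the errors are concentrated near a Cantor family of hyperplanes crossed by the fluid.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and $0<\gamma<1$. We study the Cauchy problem
\begin{equation}\label{NS}
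\left\{\begin{array}{l}
\partial_t v+\dv(v\otimes v)+\nabla p+\nu\lap v=0\\
\dv v=0\\
v(\cdot,0)=\overline v
\end{array}\right.
\end{equation}
on $\T^d=\R^d/\Z^d$, where $\lap$ is the Fourier multiplier $|2\pi k|^{2\gamma}$. Unless stated otherwise $\nu=1$. The total energy of $v$ is
\[
e_{tot}(t):=\frac12\|v(t)\|_{L^2}^2+\nu\int_0^t\|(-\Delta)^{\gamma/2}v(t')\|_{L^2}^2\,dt' .
\]
A \emph{Leray--Hopf solution} is a distributional solution in $L^\infty_tL^2_x\cap L^2_{t,loc}H^\gamma_x$, weakly continuous in $L^2$, such that $e_{tot}(t)\le e_{tot}(t_0)$ for $t_0=0$, for almost every $t_0>0$, and for all $t>t_0$. The following is classical. See \cite[Theorem 1.1]{CDD} for $d=3$; the Galerkin proof is the same in every dimension.

\begin{theorem}\label{t:exist}
For $\nu>0$, every divergence-free $\overline v\in L^2(\T^d)$ is the initial datum of a global Leray--Hopf solution of \eqref{NS}.
\end{theorem}

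For $d=3$, Colombo, De Lellis and De Rosa \cite{CDD} showed that these solutions are not unique when $\gamma<1/5$. De Rosa \cite{DR} then proved that, if $\gamma<\beta<1/3$, some initial data admit infinitely many Leray--Hopf solutions which are $C^\beta$ and have strictly decreasing $e_{tot}$ on an interval $[0,T]$. Gorini \cite{Go} obtained a dense set of data with non-unique solutions, again for $\gamma<1/3$. Our main result extends the whole statement of \cite{DR} to its natural range.

\begin{theorem}\label{t:main}
Let $d\ge2$, $0<\gamma<1/2$ and
\begin{equation}\label{range}
0<\beta<\min\{1/3,\,1-2\gamma\}.
\end{equation}
There is a set of divergence-free data $\overline v\in C^\beta(\T^d)$, dense among the divergence-free fields of $L^2(\T^d)$, for each of which there is a time $T>0$ such that
\begin{itemize}
\item[(a)] problem \eqref{NS} has a continuum of global Leray--Hopf solutions, pairwise distinct on every interval $[0,t]$, which belong to $C^\beta(\T^d\times[0,T])\cap C([0,T];H^\gamma)$;
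\item[(b)] for each of these solutions $e_{tot}$ is strictly decreasing on $[0,T]$.
\end{itemize}
\end{theorem}

The range \eqref{range} cannot be enlarged, because of the next statement. It is a standard consequence of the commutator estimate of Constantin, E and Titi \cite{CET} (compare \cite{CD}), and we recall the proof in Appendix \ref{a:rigid}.

\begin{theorem}\label{t:rigid}
Let $v$ be a Leray--Hopf solution in $L^\infty(0,T;C^\beta)$, where $0\le\beta<1$ and $C^0$ stands for $L^\infty$. If $\beta>1/3$ or $\beta+2\gamma\ge1$, then $e_{tot}$ is constant on $[0,T]$.
\end{theorem}

Thus bounded Leray--Hopf solutions with strictly decreasing total energy exist if and only if $\gamma<1/2$. For $\gamma\ge1/3$ they exist in $C^\beta$ if and only if $\beta<1-2\gamma$. The only H\"older class that we leave undecided is $\beta=1/3$ with $\gamma<1/3$. We prove nothing about unbounded solutions for $\gamma\ge1/2$.

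Non-uniqueness for larger $\gamma$ has been obtained from instabilities. This was first done with a force \cite{ABC,AC,KMS}. For the unforced equations with $d=3$ and $\gamma=1$ there are computer-assisted constructions \cite{HWY,CIJP} and the analytic one of Hou, Qin, Song and Zhang \cite{HQSZ}. These methods produce solutions that are smooth for positive times, and so they do not give (b). Two works based on convex integration are closer to ours. Bulut, Huynh and Palasek \cite{BHP} constructed non-unique $C^\beta$ weak solutions in the range \eqref{range}, for $d\ge3$. Their solutions have intervals of smoothness and are not Leray--Hopf, and they ask whether some form of the energy inequality can be achieved. Novack and Vicol \cite{NV}, building on \cite{BMNV}, constructed non-conservative solutions of the three-dimensional Euler equations in $C^0_t(H^{1/2-}\cap L^{\infty-})$.

The exponent $1/3$ is a real obstacle for spatially homogeneous schemes. For such schemes $v(t)\in H^\gamma$ amounts to $v(t)\in C^\gamma$, and this space is subcritical when $\gamma>1/3$. The solution must therefore be intermittent in space. To arrange this, we make the fluid move with velocity close to $e_1$ by a Galilean transformation, and we let $x_1$ play the role that time has in the gluing technique. Errors at frequency $\lambda$ are collected along trajectories in slabs of width about $\lambda^{\beta-1}$, and are cancelled downstream by shear waves. The waves solve the equations to high order, except in the thin layers where they are switched on and off. These layers occupy a volume of about $\lambda^{3\beta-1}$, so the energy at frequency $\lambda$ is about $\lambda^{\beta-1}$. This is the origin of the condition $\beta+2\gamma<1$.

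The pressure and $\lap$ are non-local and do not respect this localization. For this reason we construct all frequencies at once, as the solution of a closed system of transport equations, and we assign the long-range interactions to the lower frequencies. The energy is prescribed by a feedback law acting on auxiliary waves.

Several ideas are borrowed. The framework is that of De Lellis and Sz\'ekelyhidi \cite{DS}. Gluing is due to Isett \cite{Is}, and cut-offs that are not functions of time alone were used to control the energy in \cite{BDSV}. Errors are concentrated on short time intervals in \cite{CL,DH,BHP}, and different directions are used one after another in \cite{CL,GR}. Nearly geometric frequencies, and the counting of derivatives in two regimes, appear in \cite{BMNV,NV}. Feeding an error back into the amplitudes goes back to K\"all\'en \cite{Ka}.

Our estimates are uniform in the viscosity. As a consequence, the vanishing viscosity theorem of \cite{DR} holds in the range \eqref{range}, and with a fixed initial datum.

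\begin{theorem}\label{t:visc}
Under the assumptions of Theorem \ref{t:main} there are $\overline v$, $T>0$, a sequence $\nu_n\downarrow0$ and Leray--Hopf solutions of \eqref{NS} with viscosity $\nu_n$ and datum $\overline v$ which converge in $C^\beta(\T^d\times[0,T])$ to a solution of the Euler equations with strictly decreasing kinetic energy.
\end{theorem}

\section{Proof of Theorem \ref{t:main}}

We shall prove a more precise statement, in which the anomalous dissipation is prescribed. We write $\|\cdot\|_\beta$ for the norm of $C^\beta(\T^d)$.

\begin{theorem}\label{t:presc}
Let $0<\beta<1/3$ and $0<\gamma\le s<(1-\beta)/2$. Let $u_0$ be smooth and divergence free, and let $\varepsilon>0$. There are $T,M>0$ and a divergence-free $\overline v$ with $\|\overline v-u_0\|_\beta\le\varepsilon$ such that the following holds. For every $\nu\in[0,1]$ and every continuous $\DD:[0,T]\to[-1,1]$, problem \eqref{NS} has a weak solution with
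\[
\|v\|_{C^\beta(\T^d\times[0,T])}+\|v\|_{C([0,T];H^s)}\le M,\qquad e_{tot}(t)=e_{tot}(0)-\int_0^t\DD\quad\text{for all }t\in[0,T].
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:presc} with $s=\gamma$, $\nu=1$ and $\DD\equiv c\in(0,1]$. Then $e_{tot}(t)=e_{tot}(0)-ct$, so (b) holds and different values of $c$ give solutions that differ on every $[0,t]$. We continue each solution after time $T$ by Theorem \ref{t:exist}, with datum $v(T)$. The data are dense because $u_0$ and $\varepsilon$ are arbitrary.
\end{proof}

\section{Estimates for transport equations and convolution operators}

\subsection{Parameters and weighted norms}\label{s:param}
In this section, in Proposition \ref{p:main} and in Section \ref{s:scheme}, the exponent $\beta\in(0,1/3)$ is rational and $\gamma<s<(1-\beta)/2$. Fix an integer $P$ such that
\[
\beta P\in\Z,\qquad (1-3\beta)P\ge20,\qquad (1-\beta-2s)P\ge20,
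\]
and let $N=2P^2$. For a large integer $a$ set
\begin{gather*}
\lambda_q=a^{Pq},\qquad \delta_q=\lambda_q^{-2\beta},\qquad \tau_q=a^{-10}\delta_q^{-1/2}\lambda_q^{-1},\qquad \sigma_q=a^{17+2\beta P}\tau_{q+1},\\
\Lambda_q=a^{-3}\lambda_{q+1},\qquad r_q=a/\Lambda_q,\qquad \mu_q=r_q\delta_{q+1}^{1/2}=a^{14}\tau_{q+1}\delta_{q+1}.
\end{gather*}
We only consider $q\ge q_0$, where $q_0$ is any integer so large that
\begin{equation}\label{q0}
\delta_q^{1/2}\le a^{-2N},\qquad \lambda_{q+1}^{2s}\tau_q\le a^{-N},\qquad \delta_{q+1}\ge a\tau_q\qquad\text{for all }q\ge q_0 .
\end{equation}
These inequalities compare powers of $a$, so $q_0$ does not depend on $a$. We have
\begin{equation}\label{scales}
r_q\le 2a/\lambda_{q-1}\le\tau_{q+1}\le\sigma_q\le a^{-3}\tau_q,\qquad \lambda_q\le a^{-10}\Lambda_q .
\end{equation}

The parameter $a$ is chosen last. We write $X\lesssim Y$ for $X\le C(\log a)^CY$. Here $C$ may depend on the fixed parameters, including $q_0$, and on the number of derivatives involved. It does not depend on $a$, $q$, $t$, $\nu$ or on the last level $\bar q$ introduced below. We write $o(1)$ for a quantity whose modulus is $\lesssim a^{-1}$.

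Functions may depend on an extra variable $\theta\in\T$. We denote by $\langle f\rangle$ the mean in $\theta$, and by $\partial_\theta^{-1}$ the primitive with zero mean. The symbol $\nabla$ refers to $x$ only. A \emph{weight} at level $q$ is a positive function $\omega(x_1)$ whose logarithm is $3/\tau_{q+1}$-Lipschitz. We say that $f\in\OO_q(\omega)$ if
\[
|\nabla^k\partial_\theta^jf|\lesssim\omega\,\lambda_q^k\,a^{j-\min\{k+j,N\}}\qquad\text{for all }k,j\ge0,
\]
and we define the pointwise quantity
\[
|f|_q:=\max_{k+j\le N}(a/\lambda_q)^k|\nabla^k\partial_\theta^jf| .
\]
Thus $f\in\OO_q(\omega)$ implies $|f|_q\lesssim\omega$.

Fix a radial $\phi\in C_c^\infty(B_1)$ with integral $1$ and vanishing moments of orders $1,\dots,N$, and let $\phi_\kappa=\kappa^d\phi(\kappa\,\cdot)$. Set
\[
J_q=\phi_{\lambda_q}*,\qquad Q_q=\phi_{\lambda_q/a}*,\qquad Q_{q_0-1}=0 .
\]
On functions of $\theta$, the operator $J_q$ also includes a mollification in $\theta$ at scale $1/a$, with the same vanishing moments.

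\begin{lemma}\label{l:calc}
\begin{itemize}
\item[(i)] We have $\OO_q(\omega)\cdot\OO_q(\omega')\subset\OO_q(\omega\omega')$. A smooth function of an element of $\OO_q(1)$, which takes values in a fixed compact subset of its domain, lies in $\OO_q(1)$. The operators $\nabla$, $\partial_\theta$, $\partial_\theta^{-1}$ multiply the weight by $\lambda_q$, $a$, $1$ respectively.
\item[(ii)] If $|f|_q\le\omega$, then $J_qf\in\OO_q(\omega)$ and $|(1-J_q)f|\lesssim a^{-N}\omega$. If moreover $f$ does not depend on $\theta$, then $|(1-J_q)f|_{q+1}+|(1-J_q^2)f|_{q+1}\lesssim a^{-N}\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the Leibniz and Fa\`a di Bruno formulas, because $k\mapsto\min\{k,N\}$ is subadditive. To estimate $J_qf$, put up to $N$ derivatives on $f$ and the rest on the kernel. Taylor's formula of order $N-k$ gives $|\nabla^k(1-J_q)f|\lesssim a^{-N}\lambda_q^k\omega$ for $k\le N$, and likewise for $J_q^2$. Finally, $\lambda_q\le\lambda_{q+1}/a$.
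\end{proof}

\subsection{Transport estimates}
We identify an interval of $\T$ with the slab of points whose first coordinate lies in it.

\begin{lemma}\label{l:transport}
Let $(\partial_t+u\cdot\nabla)f=Mf+g$ in a slab of width at most $4\tau_q$, where $u^1\ge1/2$ and $\nabla u,M\in\OO_q(a^{-10}\tau_q^{-1})$. Assume that $f$ vanishes at $t=0$ and near the left boundary. If $g\in\OO_q(\omega)$ with $\omega$ constant, then $f\in\OO_q(\tau_q\omega)$.
\end{lemma}

\begin{proof}
Every backward trajectory reaches $t=0$ or the left boundary within time $8\tau_q$. Differentiating gives
\[
|(\partial_t+u\cdot\nabla)\nabla^k\partial_\theta^jf|\le|\nabla^k\partial_\theta^jg|+C_k\sum_{i=0}^k\big(|\nabla^i\nabla u|+|\nabla^iM|\big)|\nabla^{k-i}\partial_\theta^jf| ,
\]
where $u$ and $M$ do not depend on $\theta$. We conclude by Gr\"onwall's inequality, induction on $k$ and Lemma \ref{l:calc}(i).
\end{proof}

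\subsection{Convolution operators}
Let $\PP$ be the Leray projector. We write $f\equiv g$ if $f-g$ is a gradient, and
\[
u\odot z=u\otimes z+z\otimes u,\qquad \EE(v)=\partial_tv+\dv(v\otimes v).
\]
Let $\kappa>\kappa'$. By Newton's theorem $\phi_\kappa-\phi_{\kappa'}=\Delta G$, where $G$ is smooth, even and supported in $B_{1/\kappa'}$, and $|\nabla^kG(y)|\lesssim(|y|+1/\kappa)^{2-d-k}$ for $k\ge1$. Hence $\PP(\phi_\kappa-\phi_{\kappa'})*=(\Delta-\nabla\dv)G*$. We use this in two ways.

First, set $B_{q,q}=J_q-Q_{q-1}$ and $B_{q,p}=Q_q-Q_{q-1}$ for $p>q$, so that
\begin{equation}\label{telescope}
\sum_{q=q_0}^pB_{q,p}=J_p .
\end{equation}
Let $K_{q,p}$ be the kernel on $\R^d$ of $\PP\dv B_{q,p}$. With $\kappa=\lambda_q$ if $p=q$, and $\kappa=\lambda_q/a$ if $p>q$,
\begin{equation}\label{Kest}
\|\nabla^kK_{q,p}\|_{L^1}\lesssim\kappa^{k+1},\qquad \int\min\{|y|,1\}\,|\nabla^kK_{q,p}(y)|\,dy\lesssim\kappa^k .
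\end{equation}
For $q>q_0$ the kernel is supported in the ball of radius $a/\lambda_{q-1}$, so by \eqref{scales} it respects weights at level $q$. For $q=q_0$ we take for $G$ the Newtonian potential of $\phi_\kappa$. The support is then not compact, but \eqref{Kest} still holds and we shall only use constant weights.

Second, set $B_q=Q_{q+1}-\phi_{1/r_q}*=\Delta G_q*$. Let $L_q$ be the kernel of $\PP B_q$, and let $\RR_qf=\nabla G_q*f+(\nabla G_q*f)^T$. Then $\RR_qf$ is symmetric and $\dv\RR_qf\equiv B_qf$. These kernels are supported in the ball of radius $r_q$, and
\begin{equation}\label{Lest}
\|\nabla^kL_q\|_{L^1}+r_q^{-1}\|\nabla^{k+1}G_q\|_{L^1}\lesssim(\lambda_{q+1}/a)^k .
\end{equation}

\begin{lemma}\label{l:comm}
Let $K$ be one of the kernels $K_{q,p}$, $L_q$, let $u,u'$ be divergence free, and let $z=K*Y$. Then
\[
\partial_tz+\dv(u\odot z)=K*(\partial_tY+u'\cdot\nabla Y)+\dv\CC[K,u,u',Y],
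\]
where $\CC[K,u,u',Y](x)=\int\big(u(x)-u'(x-y)\big)\odot\big(K(y)Y(x-y)\big)\,dy$.
\end{lemma}

\begin{proof}
We have $\CC^{ij}=(u\odot z)^{ij}-K^i*(u'^jY)-K^j*(u'^iY)$. Apply $\partial_j$ and use $\partial_jK^j=0$ and $\partial_ju'^j=0$.
\end{proof}

\subsection{Oscillatory profiles}\label{s:profiles}
On a slab, consider a phase $\varphi=\mathsf k\cdot(x-te_1)+\psi(x,t)$, where $\mathsf k$ belongs to a fixed finite subset of $\Z^d\setminus\{0\}$. For a function $U(x,t,\theta)$ supported at distance at least $\tau_{q+1}$ from the boundary of the slab, define $U^\sharp(x,t)=U(x,t,\Lambda_q\varphi(x,t))$ and
\[
\widetilde\nabla=\nabla+\Lambda_q\nabla\varphi\,\partial_\theta,\qquad
\widetilde S_yU(x,\theta)=U\big(x-y,\theta+\Lambda_q(\varphi(x-y)-\varphi(x))\big),\qquad
\widetilde KU=\int K(y)\widetilde S_yU\,dy .
\]
The change of variable $\theta\mapsto\theta+\Lambda_q\varphi$ turns these operators into the ordinary gradient, translation and convolution in $x$. So they obey the usual identities, and $(\widetilde\nabla U)^\sharp=\nabla U^\sharp$ and $(\widetilde KU)^\sharp=K*U^\sharp$. They also preserve the condition $\langle U\rangle=0$.

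\begin{lemma}\label{l:profile}
Assume that $\nabla\psi\in\OO_q(a^{-10})$ and $U\in\OO_q(\omega)$.
\begin{itemize}
\item[(i)] We have $\widetilde\nabla U\in\OO_q(a\Lambda_q\omega)$ and $|U^\sharp|_{q+1}\lesssim\omega$. Moreover $\widetilde S_yU\in\OO_q(\omega)$ uniformly for $|y|\le r_q$.
\item[(ii)] If $\langle U\rangle=0$, then $(1-\widetilde B_q)U\in\OO_q(a^{-N}\omega)$, and $|\int U^\sharp dx|\lesssim a^{-10}\int\omega\,dx$, the integrals being over the slab.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first claim follows from Lemma \ref{l:calc}(i). It implies the second, since $a\Lambda_q\le\lambda_{q+1}/a$. For the third, let $h=\Lambda_q(\varphi(\cdot-y)-\varphi)$. Then $\nabla h\in\OO_q(\Lambda_qr_q\lambda_qa^{-10})\subset\OO_q(\lambda_q/a)$. The derivative $\nabla^k\partial_\theta^j\widetilde S_yU$ is a sum of products of $n$ factors $\nabla^{k_i}\nabla h$ and of $\nabla^{k'}\partial_\theta^{j+n}U$, with $n+k'+\sum k_i=k$. Each product obeys the required bound.

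(ii) By Taylor's formula, the vanishing moments and (i), the weight of $(1-\widetilde Q_{q+1})U$ is $(a\Lambda_q\cdot a/\lambda_{q+1})^N\omega=a^{-N}\omega$. Next, put $U_1=|\nabla\varphi|^{-2}\partial_\theta^{-1}U\otimes\nabla\varphi$. Then $U_1\in\OO_q(\omega)$ has zero mean, and
\[
U=\Lambda_q^{-1}\tdv U_1-\Lambda_q^{-1}\dv U_1 .
\]
Insert this in $\widetilde{\phi_{1/r_q}}U$. In the first term the derivative moves to the kernel, which gains $(r_q\Lambda_q)^{-1}=a^{-1}$. The second term gains $\lambda_q/\Lambda_q\le a^{-10}$. Repeating this $N$ times proves the first claim. The same identity gives $\int U^\sharp=-\Lambda_q^{-1}\int(\dv U_1)^\sharp$, which proves the second.
\end{proof}

\section{The main proposition and proofs of Theorems \ref{t:visc} and \ref{t:presc}}

\subsection{The main proposition}
The next statement replaces the usual inductive step. It produces the levels $q_0,\dots,\bar q$ simultaneously, and all of them depend on $\bar q$.

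\begin{proposition}\label{p:main}
Fix the parameters of Section \ref{s:param} and a sequence $(C_k)$. If $a$ is large enough, the following holds. Let $\nu\in[0,1]$, let $\DD:[0,\tau_{q_0}]\to[-1,1]$ be continuous, and let $v_*$ be a smooth solution of the equations in \eqref{NS} on $[0,\tau_{q_0}]$ such that
\begin{equation}\label{base}
|\nabla^k(v_*-e_1)|\le C_ka^{-N}\qquad\text{for all }k\ge0 .
\end{equation}
Then for every $\bar q\ge q_0$ there are divergence-free fields $v_{q_0}=v_*,\dots,v_{\bar q+1}=:v$, smooth in $x$ and $C^1$ in $t$, and a tensor $R$, such that on $[0,\tau_{q_0}]$
\begin{gather}
\EE(v)+\nu\lap v\equiv\dv R,\qquad \|R\|_0\le\delta_{\bar q+2},\label{m1}\\
\|v_{q+1}-v_q\|_0+\lambda_{q+1}^{-1}\|v_{q+1}-v_q\|_1\lesssim\delta_{q+1}^{1/2},\qquad \|v\|_{H^s}^2\le\delta_{q_0+1}/\tau_{q_0},\label{m2}\\
\Big|e_{tot}(t)-e_{tot}(0)+\int_0^t\DD\Big|\le\delta_{\bar q+2}.\label{m3}
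\end{gather}
Moreover $v(\cdot,0)$ is determined by $v_*(\cdot,0)$ and $\bar q$.
\end{proposition}

\subsection{Proof of Theorem \ref{t:presc}}
Call $\beta_0,s_0$ the exponents in the theorem. Choose $\beta_0<\beta'<\beta<1/3$, with $\beta$ rational, and $s_0<s<(1-\beta)/2$. Take $q_0$ so large that \eqref{q0} holds and $Pq_0(\beta-\beta')>N$.

By the energy method (see \cite[Chapter 3]{MB} and \cite[Section 3.2]{DR}), the datum $u_0$ has a smooth solution $u$ on some interval $[0,T_0]$, with $T_0$ and all $C^k$ bounds independent of $\nu\in[0,1]$. Let $\kappa=a^{-N}$. Then
\[
v_*(x,t)=e_1+\kappa\,u(x-te_1,\kappa t)
\]
solves the equations with viscosity $\kappa\nu$ and satisfies \eqref{base}. Put $T=\kappa\tau_{q_0}$, fix $a$ large, and apply Proposition \ref{p:main} with viscosity $\kappa\nu$ and rate $\kappa^3\DD(\kappa t)$. Call $v^{\bar q}$ the resulting field. By \eqref{m2} and interpolation,
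\begin{equation}\label{close}
\|v^{\bar q}-v_*\|_{\beta'}\lesssim\lambda_{q_0}^{\beta'-\beta}.
\end{equation}
So $v^{\bar q}$ is bounded in $L^\infty_t(C^{\beta'}\cap H^s)$, and by \eqref{m1} $\partial_tv^{\bar q}$ is bounded in $L^\infty_tH^{-1}$. The sequence is therefore precompact in $C_t(C^{\beta_0}\cap H^{s_0})$.

The fields $v^{\bar q}(\cdot,0)$ do not depend on $\nu$ or $\DD$. We first fix a subsequence along which they converge. Then, for each $\nu$ and $\DD$, we extract a further subsequence along which $v^{\bar q}$ converges to some $v$. All these limits have the same initial datum. They are weak solutions by \eqref{m1}, and by \eqref{m3} their total energy decreases at the rate $\kappa^3\DD(\kappa t)$.

The Littlewood--Paley pieces of $v$ satisfy $\|P_jv\|_0\le C2^{-j\beta'}$. Since $2\gamma<1$, the equation gives $\|\partial_tP_jv\|_0\le C2^{j(1-\beta')}$. Summing in $j$ shows that $v\in C^{\beta'}_{x,t}$, with a bound independent of $\nu$ and $\DD$.

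Finally, the field $\kappa^{-1}\big(v(x+\kappa^{-1}te_1,\kappa^{-1}t)-e_1\big)$ solves \eqref{NS} with viscosity $\nu$ on $[0,T]$. The mean of $v$ is constant, so the total energy of this field decreases at the rate $\DD$. By \eqref{close}, its datum differs from $u_0$ in $C^{\beta_0}$ by $\lesssim a^N\lambda_{q_0}^{\beta'-\beta}$. This is a negative power of $a$, so the difference is at most $\varepsilon$ for large $a$. \qed

\subsection{Proof of Theorem \ref{t:visc}}
Apply Theorem \ref{t:presc} with a slightly larger $\beta$, with $s=\gamma$ and $\DD\equiv1$, and let $\nu\downarrow0$. The datum is fixed and the bounds are uniform. So a subsequence converges in $C^\beta(\T^d\times[0,T])$, and the viscous terms tend to zero. The limit solves the Euler equations and has kinetic energy $\frac12\|\overline v\|_{L^2}^2-t$. \qed

\section{The convex integration scheme and proof of the main proposition}\label{s:scheme}

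The fields have the form
\begin{equation}\label{ansatz}
v_{q_0}=v_*,\qquad u_q=v_q+z_q,\qquad v_{q+1}=u_q+w_{q+1}\qquad(q_0\le q\le\bar q),
\end{equation}
where $z_q$ is a gluing corrector and $w_{q+1}$ is a sum of shear waves. We write $D_q=\partial_t+u_q\cdot\nabla$, and sums over levels stop at $\bar q$. Sections \ref{s:glue}--\ref{s:stress} describe a closed system of equations, which is solved in Section \ref{s:est}.

\subsection{Cells and weights}
The \emph{cells} of level $q$ are the intervals $[i\tau_q,(i+1)\tau_q]\subset\T$. Note that $1/\tau_q$, $\tau_q/\tau_{q+1}$ and $\sigma_q/\tau_{q+1}$ are integers. Some cells are called \emph{reservoirs}. All cells of level $q_0$ are reservoirs. In each reservoir of level $q$ we choose a \emph{block} of $a^2\sigma_q/\tau_{q+1}$ consecutive cells of level $q+1$, and these are the reservoirs of level $q+1$. Let $n_q$ be the number of reservoirs of level $q$, and put
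\[
\ell_q=\frac{\tau_q}{4(d^2+1)},\qquad F_q=n_q\delta_{q+1},\qquad \BB_q=F_q\ell_q .
\]
These last two numbers measure the energy flux and the energy at level $q$. From Section \ref{s:param},
\begin{equation}\label{FB}
F_{q+1}=a^{19}F_q,\qquad F_{q_0}=\frac{\delta_{q_0+1}}{\tau_{q_0}}\ge a,\qquad \BB_q\le\delta_{q+1},\qquad \lambda_{q+2}^{2s}\BB_{q+1}\le a^{-1}\lambda_{q+1}^{2s}\BB_q .
\end{equation}

Fix a smooth nondecreasing $\Theta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Divide each cell of level $q$ into $d^2+1$ \emph{slots} $[y_j-\ell_q,y_j+3\ell_q]$, and set
\[
\chi_j(x_1)=\Theta\Big(\frac{x_1-y_j}{\sigma_q}\Big)\Theta\Big(\frac{y_j+\ell_q-x_1}{\sigma_q}\Big),\qquad 1\le j\le d^2 .
\]
The last slot is used only in reservoirs. Number these by $i=1,\dots,n_q$. In the $i$-th one, with $y=y_{d^2+1}$, set
\[
\chi(x_1)=\Theta\Big(\frac{x_1-y}{\sigma_q}\Big)\Theta\Big(\frac{y+3\sigma_q+i\ell_q/n_q-x_1}{\sigma_q}\Big),\qquad
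\zeta(x_1)=\frac1{\sigma_q}\Theta'\Big(\frac{x_1-y-\sigma_q}{\sigma_q}\Big).
\]
The functions $\chi_j'$, $\chi'$, $\zeta$ are supported in intervals of length $\sigma_q$, at most $2d^2+3$ per cell, which we call \emph{screens}. Let $\Sigma_q$ be the union of the screens and blocks in the cells of level $q$. Define
\begin{gather*}
h_q(x_1)=\max\big\{a^{-N/2},\,e^{-\dist(x_1,\Sigma_q)/\tau_{q+1}}\big\},\\
\rho_{q_0}=\delta_{q_0+1},\qquad \rho_{q+1}=\delta_{q+2}\,h_q\min\{1,\tau_q\rho_q/\mu_q\}.
\end{gather*}
The weight $\rho_q(x_1)$ will bound the energy density of $w_{q+1}$.

\begin{lemma}\label{l:weights}
The function $\log\rho_q$ is $2/\tau_q$-Lipschitz, and $\rho_q\le\delta_{q+1}$ with equality on the reservoirs. Moreover
\begin{gather}
\tau_{q+1}\rho_{q+1}\le\tfrac12\tau_q\rho_q,\qquad a^{-N}\rho_q+\min\{\tau_q\rho_q,\mu_q\}\frac{h_q}{\sigma_q}\le2a^{-3}\rho_{q+1},\label{w1}\\
\int\rho_q\lesssim\BB_q,\qquad \int\rho_q^{1/2}\lesssim\delta_{q+1}^{-1/2}\BB_q,\qquad \int\rho_q\frac{h_q}{\sigma_q}\lesssim a^2F_q .\label{w2}
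\end{gather}
\end{lemma}

\begin{proof}
We have $\delta_{q+2}/\mu_q=a^3/\sigma_q$ and $1\le\tau_q\delta_{q+1}/\mu_q\le a^P$. The first assertions follow by induction. Also
\[
\rho_{q+1}=a^3\min\{\tau_q\rho_q,\mu_q\}h_q/\sigma_q\qquad\text{and}\qquad\rho_{q+1}\ge a^{-P-N/2}\rho_q ,
\]
which give \eqref{w1}.

Let $\omega_q=(\rho_q/\delta_{q+1})^{1/P}\le1$ and $\Phi_q=\tau_q^{-1}\int\omega_q$. Then $\omega_{q+1}\le h_q^{1/P}\min\{1,a\omega_q\}$, and
\[
h_q^{1/P}\le a^{-P}+\sum_Je^{-\dist(\cdot,J)/(P\tau_{q+1})},
\]
where $J$ runs over the blocks and screens. For the blocks we bound the minimum by $1$, and for the other terms by $a\omega_q$. Since $\omega_q$ is comparable to a constant on each cell and $\tau_q\le a^P\tau_{q+1}$, we get
\[
\Phi_{q+1}\le Cn_{q+1}+Ca\frac{\sigma_q}{\tau_{q+1}}\Phi_q,\qquad\text{that is}\qquad \frac{\Phi_{q+1}}{n_{q+1}}\le C+\frac Ca\,\frac{\Phi_q}{n_q}.
\]
As $\Phi_{q_0}=n_{q_0}$, it follows that $\Phi_q\lesssim n_q$. This gives the first two bounds in \eqref{w2}. The third follows from the first, because the integral of $h_q$ over a cell is $\lesssim a^2\sigma_q$.
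\end{proof}

For a cell $I$ let $\rho_I=\max_I\rho_q$. We call $I$ \emph{active} if $\tau_q\rho_I\ge\mu_q$, and \emph{passive} otherwise. Reservoirs are active. We shall use that
\begin{equation}\label{active}
r_q\rho_q^{1/2}\lesssim\min\{\tau_q\rho_q,\mu_q\}\ \text{ on active cells},\qquad \tau_q\rho_q=\min\{\tau_q\rho_q,\mu_q\}\ \text{ on passive cells}.
\end{equation}

\subsection{Gluing step}\label{s:glue}
Let $\xi_1,\dots,\xi_{d^2}$ be the vectors $e_i$ and $e_i\pm e_l$, $i<l$. The matrices $\xi_j\otimes\xi_j$ span the symmetric matrices. Hence there are linear forms $\mathsf L_j$ with $\sum_j\mathsf L_j(X)\xi_j\otimes\xi_j=X$ for all symmetric $X$. Also $\sum_jc_j^0\,\xi_j\otimes\xi_j=\Id$, where $c_j^0=1/d$ for the vectors $e_i$ and $c_j^0=1/(2d)$ for the others.

Let $\{\eta_I(x_1)\}$ be a partition of unity at scale $\tau_q$, with $\eta_I$ supported in the interior of the union of the two cells preceding $I$. For each cell $I$ we introduce a symmetric tensor $X_I$ on the union of $I$ and the three preceding cells. It vanishes at $t=0$ and near the left boundary, and it solves
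\begin{equation}\label{eqX}
D_qX_I=-\eta_IJ_qE_q .
\end{equation}
The error $E_q$ is defined in \eqref{defE} below. Note that $D_qX_I=0$ on $I$.

If $I$ is passive we simply cut off $X_I$ on a screen:
\[
Y_I=\big(1-\Theta((x_1-y_1)/\sigma_q)\big)X_I .
\]
If $I$ is active we put
\begin{gather*}
c_j=a^{-1}\tau_q\rho_Ic_j^0+\mathsf L_j(X_I),\qquad
\Theta_j(x_1)=\frac{\int_{-\infty}^{x_1}\chi_j^2}{\int\chi_j^2},\qquad
\alpha_j=\chi_j\Big(\frac{c_j}{\int\chi_j^2}\Big)^{1/2},\\
Y_I=X_I+a^{-1}\tau_q\rho_I\Theta_1\Id-\sum_j\Theta_jc_j\,\xi_j\otimes\xi_j .
\end{gather*}
In both cases $Y_I$ vanishes near the two ends of its slab, and we extend it by zero. The tensor $Y_q=\sum_IY_I$ satisfies
\begin{equation}\label{DY}
D_qY_q=-J_qE_q-u_q^1S_q-\Pi_q+\pi_q\Id,
\end{equation}
where
\[
S_q=\sum_{I\text{ active}}\sum_j\alpha_j^2\xi_j\otimes\xi_j,\qquad
\Pi_q=\sum_{I\text{ passive}}\frac{u_q^1}{\sigma_q}\Theta'\Big(\frac{x_1-y_1}{\sigma_q}\Big)X_I,\qquad
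\pi_q=\sum_{I\text{ active}}a^{-1}\tau_q\rho_Iu_q^1\Theta_1' .
\]
We define
\[
z_q=\sum_{p\ge q}K_{q,p}*Y_p,\qquad \CC_q=\sum_{p\ge q}\CC[K_{q,p},u_q,u_p,Y_p].
\]
Thus the low frequencies of $\PP\dv Y_p$ are included in the velocity of the earlier levels. By Lemma \ref{l:comm},
\begin{equation}\label{idZ}
\EE(u_q)-\EE(v_q)\equiv\dv\Big(\sum_{p\ge q}B_{q,p}D_pY_p+\CC_q-z_q\otimes z_q\Big).
\end{equation}

\subsection{Perturbation step}
The waves live in \emph{windows}. Each window has a cut-off $\chi$, a direction $\xi$, a wave vector $\mathsf k\perp\xi$ and an amplitude $\alpha$. Each active cell has $d^2$ \emph{main windows}, with $(\chi,\xi,\alpha)=(\chi_j,\xi_j,\alpha_j)$ and with $\mathsf k$ a fixed nonzero integer vector orthogonal to $\xi_j$. Each reservoir also has a \emph{reservoir window} in its last slot, with $\xi=e_2$, $\mathsf k=e_1$ and
\begin{equation}\label{defA}
\alpha=\delta_{q+1}^{1/2}\chi\sqrt{1+A},\qquad A(x_1,t)=\int_0^\infty\zeta(x_1-t')\,g_q(t-t')\,dt' .
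\end{equation}
The control $g_q$ takes values in $[0,1]$. It equals a constant $g_q^0$ for $t<0$, and is given by \eqref{defg} below for $t\ge0$. We have $0\le A\le1$ and $(\partial_t+\partial_1)A=g_q\zeta$. Let $S_q'$ be the sum of $\alpha^2e_2\otimes e_2$ over the reservoir windows. It depends only on $x_1$ and $t$, so $\dv S_q'=0$.

For each window we introduce a scalar $\psi(x,t)$ and a vector $V(x,t,\theta)$ on its slot. They vanish at $t=0$ and near the left boundary, and they solve
\begin{equation}\label{eqV}
D_q\psi=-\bar\chi\,\mathsf k\cdot(u_q-e_1),\qquad D_qV=-J_q\NN .
\end{equation}
Here $\bar\chi(x_1)$ is a cut-off at scale $\tau_q$, supported inside the slot and equal to $1$ near the support of $\chi$. On that support the phase $\varphi=\mathsf k\cdot(x-te_1)+\psi$ satisfies $D_q\varphi=0$. With the notation of Section \ref{s:profiles}, define
\begin{gather*}
m_0=\sqrt2\,\alpha\cos(2\pi\theta)\,\xi,\qquad m=m_0+\chi V,\qquad W=\widetilde L_qm,\qquad w_{q+1}=\sum_{\text{windows}}W^\sharp,\\
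\widetilde\CC=\int\big(u_q(x)-u_q(x-y)\big)\odot\big(L_q(y)\widetilde S_ym\big)\,dy,\qquad
Z=\widetilde\CC+W\otimes W-\langle W\otimes W\rangle,\qquad \NN=\tdv Z .
\end{gather*}
The functions $V,m,W,Z,\NN$ have zero mean in $\theta$, and $\tdv W=0$. The fields $W^\sharp$ of different windows of level $q$ have disjoint supports. The residual of a window is
\begin{equation}\label{deff}
f:=D_qm+\NN=D_qm_0+u_q^1\chi'V+\chi(1-J_q)\NN+(1-\chi)\NN .
\end{equation}
In a main window $D_q\alpha=u_q^1\chi_j'(c_j/\int\chi_j^2)^{1/2}$. In a reservoir window $D_q\alpha$ is computed from $D_qA=g_q\zeta+(u_q^1-1)\partial_1A$. So $f$ contains no time derivatives of the unknowns.

Since $D_qm^\sharp=(D_qm)^\sharp$, Lemma \ref{l:comm} gives
\begin{equation}\label{eqW}
\partial_tW^\sharp+\dv(u_q\odot W^\sharp)=L_q*(D_qm)^\sharp+\dv\widetilde\CC^\sharp .
\end{equation}
We add $\dv(W\otimes W)^\sharp$, write $\dv Z^\sharp=B_q\NN^\sharp+\dv(1-B_q)Z^\sharp$, and use $B_qf^\sharp\equiv\dv\RR_qf^\sharp$. This yields
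\begin{equation}\label{idW}
\EE(v_{q+1})-\EE(u_q)\equiv\dv\sum_{\text{windows}}\Big(\langle W\otimes W\rangle+\RR_qf^\sharp+(1-B_q)Z^\sharp\Big).
\end{equation}

\subsection{The Reynolds stress and the feedback}\label{s:stress}
By \eqref{telescope} we have $v-v_*=\PP\dv\sum_q\Omega_q$, where
\[
\Omega_q=J_qY_q+\sum_{\text{windows}}\RR_qm^\sharp .
\]
Recall that $\lap\Omega(x)=c_{d,\gamma}\int_{\R^d}(\Omega(x)-\Omega(x-y))|y|^{-d-2\gamma}dy$. Let $\vartheta_q(y)=\Theta(\lambda_q|y|/a-1)$ and $\vartheta_{q_0-1}=0$, and set $\Psi_q=c_{d,\gamma}(\vartheta_q-\vartheta_{q-1})|y|^{-d-2\gamma}$. Define
\[
\Gamma_q=-\Psi_q*\sum_{p\ge q}\Omega_p,\qquad
\Gamma_q'(x)=c_{d,\gamma}\int\frac{\Omega_q(x)-(1-\vartheta_q(y))\Omega_q(x-y)}{|y|^{d+2\gamma}}\,dy .
\]
Since $\Gamma_q'=\lap\Omega_q+\sum_{p\le q}\Psi_p*\Omega_q$, we have
\begin{equation}\label{idV}
\lap(v-v_*)\equiv\dv\sum_q(\Gamma_q+\Gamma_q').
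\end{equation}

Starting from $R_{q_0}=0$, we define the symmetric tensors
\begin{align}
E_q&=R_q+\CC_q-z_q\otimes z_q+\nu\Gamma_q+\sum_{\text{windows}}\langle W\otimes W\rangle-u_q^1S_q-S_q',\label{defE}\\
R_{q+1}&=(1-J_q^2)E_q+(1-J_q)(u_q^1S_q)-J_q\Pi_q+\nu\Gamma_q'+\sum_{\text{windows}}\big(\RR_qf^\sharp+(1-B_q)Z^\sharp\big).\label{defR}
\end{align}
Sum \eqref{idZ} and \eqref{idW} over $q$ and add $\nu$ times \eqref{idV}. By \eqref{telescope}, the terms $B_{q,p}D_pY_p$ add up to $\sum_qJ_qD_qY_q$. By \eqref{DY}, \eqref{defE} and \eqref{defR}, the total stress of level $q$ then equals $R_{q+1}-R_q+S_q'+J_q\pi_q\Id$. Therefore
\begin{equation}\label{NSR}
\EE(v)+\nu\lap v\equiv\dv R_{\bar q+1}.
\end{equation}

It remains to define the controls. The last unknown is the target value $\mathsf e(t)$ of $\|v(t)\|_{L^2}^2$, which solves
\begin{equation}\label{eqe}
\mathsf e'=-2\DD-2\nu\|(-\Delta)^{\gamma/2}v\|_{L^2}^2,\qquad \mathsf e(0)=\|v_*(0)\|_{L^2}^2+0.7\,\BB_{q_0}.
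\end{equation}
We introduce the energy gaps $\Xi_q$, $\Xi_q^*$ and the feedback law
\begin{equation}\label{defg}
\Xi_q=\mathsf e-\|v_q\|_{L^2}^2,\qquad \Xi_q^*=\mathsf e-\|u_q\|_{L^2}^2-\|w_{q+1}\|_{L^2}^2,\qquad g_q=\Theta\Big(\frac{10\,\Xi_q^*}{\BB_{q+1}}-6.5\Big).
\end{equation}

\subsection{Estimates and solution of the system}\label{s:est}
For now the constants $g_q^0\in[0,1]$ are arbitrary.

\begin{proposition}\label{p:apriori}
Assume that on $[0,t_*]$ a solution of the system, smooth in $x$ and $\theta$, satisfies at all levels and in all windows
\begin{equation}\label{H}
|u_q-e_1|\le\tfrac12,\qquad |Y_q|_q\le\tau_q\rho_q,\qquad |\NN|_q\le a^{-7}\tau_q^{-1}\rho_q^{1/2},\qquad |E_q|_q\le a^{-2}\rho_q .
\end{equation}
Then these inequalities hold with the right-hand sides multiplied by $o(1)$, and $|R_{q+1}|_{q+1}\lesssim a^{-3}\rho_{q+1}$. At $t=0$ the conclusions hold without any assumption.
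\end{proposition}

\begin{proof}
\emph{Step 1: the velocity.} Integrating \eqref{eqX} and \eqref{eqV} along trajectories gives $|X_I|\lesssim a^{-2}\tau_q\rho_I$ and $|V|\lesssim a^{-7}\rho_q^{1/2}$. Hence $c_j=a^{-1}\tau_q\rho_I(c_j^0+o(1))>0$ and $|m|\lesssim\rho_q^{1/2}$. By \eqref{w1} we have $\sum_{p\ge q}|Y_p|\le2\tau_q\rho_q$. We now use \eqref{Kest}. For $p>q$ we put all derivatives on the kernel, and for $p=q$ we put up to $N$ of them on $Y_q$. Since $\lambda_q\tau_q\rho_q\le a^{-10}\rho_q^{1/2}$, we obtain, together with \eqref{Lest},
\begin{equation}\label{incr}
z_q,\ \lambda_q^{-1}\nabla z_q\in\OO_q(a^{-10}\rho_q^{1/2}),\qquad |\nabla^kw_{q+1}|\lesssim\rho_q^{1/2}(\lambda_{q+1}/a)^k .
\end{equation}
The constants here come only from the kernels and from \eqref{H}, so they do not accumulate with $q$. Summing the geometric series and using \eqref{base} and \eqref{q0}, we get
\begin{equation}\label{vel}
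u_q-e_1\in\OO_q(a^{-N}),\qquad \nabla u_q,\nabla v_q\in\OO_q(a^{-10}\tau_q^{-1}),\qquad |u_p-u_q|\lesssim\delta_{q+1}^{1/2}\quad(p\ge q).
\end{equation}
This improves the first inequality in \eqref{H}.

\emph{Step 2: the transported quantities.} Lemmas \ref{l:calc}(ii) and \ref{l:transport} give $X_I\in\OO_q(a^{-2}\tau_q\rho_I)$ and $V\in\OO_q(a^{-7}\rho_q^{1/2})$. The gradient of $\psi$ solves
\[
D_q\nabla\psi=-(\nabla u_q)^T\nabla\psi-\nabla\big(\bar\chi\,\mathsf k\cdot(u_q-e_1)\big),
\]
so $\nabla\psi\in\OO_q(a^{-10})$ and Lemma \ref{l:profile} applies. By \eqref{scales}, all cut-offs and the functions $A$ belong to $\OO_q(1)$. Hence $Y_q\in\OO_q(a^{-1}\tau_q\rho_q)$, which improves the second inequality in \eqref{H}. Moreover
\begin{equation}\label{alpha}
\alpha\in\OO_q(\rho_q^{1/2}),\qquad D_q\alpha\in\OO_q(\rho_q^{1/2}h_q/\sigma_q),
\end{equation}
with an additional factor $a^{-1/2}$ in the main windows. For the second bound we used that $h_q=1$ on the screens, and that $(u_q^1-1)\partial_1A\in\OO_q(a^{-N}/\sigma_q)$ while $h_q\ge a^{-N/2}$.

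\emph{Step 3: the waves.} By Lemma \ref{l:profile}(i) and \eqref{Lest}, the operator $\widetilde L_q$ preserves the classes $\OO_q(\omega)$. We have $\widetilde L_qm_0=\widetilde B_qm_0-\widetilde{\nabla G_q}\,\tdv m_0$. Since $\xi\cdot\nabla\varphi=\xi\cdot\nabla\psi$, we have $\tdv m_0\in\OO_q(a^{-10}\Lambda_q\rho_q^{1/2})$. Also $\|\nabla G_q\|_{L^1}\lesssim a/\Lambda_q$. With Lemma \ref{l:profile}(ii) and the bound on $V$, this gives
\begin{equation}\label{Wm}
W-m_0\in\OO_q(a^{-7}\rho_q^{1/2}).
\end{equation}
By \eqref{vel}, $\widetilde\CC\in\OO_q(a^{-10}\tau_q^{-1}r_q\rho_q^{1/2})$. Hence $Z\in\OO_q(\rho_q)$ by \eqref{active}, and
\begin{equation}\label{divC}
\tdv\widetilde\CC\in\OO_q(a^{-8}\tau_q^{-1}\rho_q^{1/2}).
\end{equation}
From $\tdv W=0$ and $\langle W\rangle=0$ we get $\Lambda_q\nabla\varphi\cdot W=-\partial_\theta^{-1}\dv W$. Therefore
\[
\tdv(W\otimes W)=W\cdot\nabla W-(\partial_\theta^{-1}\dv W)\,\partial_\theta W\in\OO_q(a\lambda_q\rho_q).
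\]
The term $\dv\langle W\otimes W\rangle$ lies in the same class, and $\lambda_q\rho_q^{1/2}\le a^{-10}\tau_q^{-1}$. So $\NN\in\OO_q(a^{-8}\tau_q^{-1}\rho_q^{1/2})$, which improves the third inequality in \eqref{H}.

In \eqref{deff} the term $(1-\chi)\NN$ is supported within distance $r_q$ of the screens, where $h_q\ge1/e$. The term $\chi(1-J_q)\NN$ carries a factor $a^{-N}\le h_q$. Together with \eqref{alpha}, this shows that
\begin{equation}\label{fest}
|f|\lesssim\rho_q^{1/2}h_q/\sigma_q .
\end{equation}

\emph{Step 4: the stresses.} By \eqref{Lest} and \eqref{active}, $|\nabla^k\Omega_q|\lesssim\tau_q\rho_q(\lambda_{q+1}/a)^k$. We have $\|\nabla^k\Psi_q\|_{L^1}\lesssim\lambda_q^{2\gamma}(\lambda_q/a)^k$, and for $q>q_0$ the kernel $\Psi_q$ is supported in $|y|\le2a/\lambda_{q-1}$. The value $\Gamma_q'(x)$ only involves $\Omega_q$ within distance $2a/\lambda_q$ of $x$, and we split its integral at $|y|=1/\lambda_{q+1}$. Using \eqref{w1} and \eqref{q0}, we find
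\[
|\Gamma_q|_q+|\Gamma_q'|_{q+1}\lesssim\lambda_{q+1}^{2\gamma}\tau_q\rho_q\le a^{-N}\rho_q .
\]
By Lemmas \ref{l:calc}(ii) and \ref{l:profile}, the terms $(1-J_q^2)E_q$, $(1-J_q)(u_q^1S_q)$ and $(1-B_q)Z^\sharp$ are also $\lesssim a^{-N}\rho_q$ in $|\cdot|_{q+1}$. By \eqref{active} and \eqref{fest}, with all derivatives on the kernels,
\[
|J_q\Pi_q|_{q+1}+|\RR_qf^\sharp|_{q+1}\lesssim\min\{\tau_q\rho_q,\mu_q\}h_q/\sigma_q .
\]
So \eqref{w1} yields $|R_{q+1}|_{q+1}\lesssim a^{-3}\rho_{q+1}$.

Next we claim that $|\CC_q|_q\lesssim a^{-10}\rho_q$. By periodicity and \eqref{vel}, the difference $u_q(x)-u_q(x-y)$ belongs to $\OO_q(\min\{|y|,1\}a^{-10}\tau_q^{-1})$ as a function of $x$. With \eqref{Kest} and \eqref{H}, this bounds the term $p=q$. For $p>q$ we integrate in $x'=x-y$ and write
\[
u_q(x)-u_p(x')=\big(u_q(x)-u_q(x')\big)+(u_q-u_p)(x').
\]
Derivatives in $x$ then fall only on $u_q(x)$ and on $K_{q,p}(x-x')$. By \eqref{Kest} and \eqref{vel}, this term is $\lesssim(a^{-10}\tau_q^{-1}+\lambda_q\delta_{q+1}^{1/2})\tau_p\rho_p$ in $|\cdot|_q$. Since $\lambda_q\delta_{q+1}^{1/2}\le a^{-10}\tau_q^{-1}$, the claim follows by summing in $p$ with \eqref{w1}.

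Finally, $\sum\langle m_0\otimes m_0\rangle=S_q+S_q'$. So by \eqref{Wm} and \eqref{vel}, the last three terms of \eqref{defE} add up to an element of $\OO_q(a^{-7}\rho_q)$. Also $z_q\otimes z_q\in\OO_q(a^{-20}\rho_q)$. Hence $|E_q|_q\lesssim a^{-3}\rho_q$, which improves the last inequality in \eqref{H}.

\emph{Step 5: the initial time.} At $t=0$ the functions $X_I$, $\psi$, $V$ vanish, and $Y_q\in\OO_q(a^{-1}\tau_q\rho_q)$ by its definition. So the conclusions of Steps 1--3 hold. Step 4 uses the bound on $E_q$ only to estimate $R_{q+1}$, and so it applies by induction on $q$.
\end{proof}

\begin{corollary}\label{c:exist}
For large $a$ the system has a solution on $[0,\tau_{q_0}]$, smooth in $(x,\theta)$ and $C^1$ in $t$. It satisfies all the estimates above, as well as \eqref{m1} and \eqref{m2}. Moreover $\|u_q\|_{H^s}^2+\|v\|_{H^s}^2=o(1)F_{q_0}$.
\end{corollary}

\begin{proof}
There are finitely many unknowns $X_I,\psi,V,A,\mathsf e$. Apart from $\mathsf e$, each solves a transport equation on a fixed slab, with zero inflow. The transport fields and the right-hand sides are explicit functions of the unknowns at the same time. Indeed, the unknowns determine $Y_q$ and $m$, then $u_q$, $v_q$ and $g_q$, then $\NN$ and $f$, and finally $E_q$ and $R_{q+1}$ by induction on $q$.

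The unknowns enter the transport fields and the right-hand sides only through convolutions with smooth kernels, or through the numbers $g_q$. Hence there is $k_0$ such that these functions are locally Lipschitz from $C^{k_0}$ to $C^k$, for every $k$, on the open set where all $c_j$ and $u_q^1$ are positive. Picard iteration along the characteristics gives a local smooth solution. It can be continued as long as its $C^{k_0}$ norm is bounded and $c_j$, $u_q^1$ stay away from zero. By Proposition \ref{p:apriori} and continuity in time, \eqref{H} is never violated. Steps 1 and 2 then give the bounds needed for the continuation.

Now \eqref{m1} follows from \eqref{NSR}, and the first bound in \eqref{m2} follows from \eqref{incr}. By \eqref{incr}, \eqref{w2}, interpolation, \eqref{FB} and \eqref{q0},
\[
\|z_q\|_{H^s}^2+\|w_{q+1}\|_{H^s}^2\lesssim\lambda_{q+1}^{2s}\BB_q\le a^{q_0-q-N}F_{q_0}.
\]
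Since $\|v_*\|_{H^s}^2\lesssim1\le F_{q_0}/a$, the remaining claims follow.
\end{proof}

\subsection{The energy and conclusion}
The energy stored in the reservoirs, and the flux leaving them, are described by
\[
b_q(t)=\frac1{\ell_q}\int_0^{\ell_q}\Big(1-\frac{t'}{\ell_q}\Big)g_q(t-t')\,dt',\qquad \bar g_q(t)=\frac1{\ell_q}\int_0^{\ell_q}g_q(t-t')\,dt' .
\]
Since $0\le g_q\le1$, for given $\bar g_q$ the quantity $b_q$ is smallest when $g_q(t-t')$ is the indicator function of $[(1-\bar g_q)\ell_q,\ell_q]$. Hence
\begin{equation}\label{bath}
\tfrac12\bar g_q^{\,2}\le b_q\le\bar g_q .
\end{equation}

\begin{lemma}\label{l:energy}
On $[0,\tau_{q_0}]$ we have
\begin{align}
\Xi_{q+1}&=\Xi_q^*+o(1)\BB_{q+1},\label{en1}\\
\Xi_q^*&=\Xi_q-\big(\tfrac12+b_q+o(1)\big)\BB_q,\label{en2}\\
\tfrac d{dt}\Xi_q^*&=-\big(g_q-\bar g_q+o(1)\big)F_q .\label{en3}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: cross terms.} We have $\int u_q\cdot w_{q+1}=-\sum\int\nabla u_q:\RR_qm^\sharp$. By \eqref{vel}, \eqref{Lest} and \eqref{w2}, its modulus is
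\[
\lesssim a^{-10}\tau_q^{-1}r_q\delta_{q+1}^{-1/2}\BB_q\lesssim a^{-10}\mu_qn_q=a^{-15}\tau_{q+1}F_{q+1}.
\]
This proves \eqref{en1}. In the same way,
\[
\|u_q\|_{L^2}^2-\|v_q\|_{L^2}^2=-\int\nabla(u_q+v_q):\sum_{p\ge q}B_{q,p}Y_p=o(1)\BB_q .
\]

\emph{Step 2: the derivative of $\|u_q\|_{L^2}^2$.} By \eqref{DY} and the proof of Proposition \ref{p:apriori}, $|D_pY_p|\lesssim\rho_p+\rho_{p+1}$. With \eqref{w2} and \eqref{FB}, it follows that the stresses in \eqref{idZ} and \eqref{idW} at level $p$ have $L^1$ norm $\lesssim\BB_p$. Subtract from \eqref{NSR} the identities \eqref{idZ} at the levels $p>q$ and \eqref{idW} at the levels $p\ge q$. We obtain
\[
\EE(u_q)+\nu\lap v\equiv\dv\mathsf S,\qquad\|\mathsf S\|_{L^1}\lesssim\BB_q .
\]
Testing with $u_q$, and using \eqref{vel} and Corollary \ref{c:exist}, gives $\frac d{dt}\|u_q\|_{L^2}^2=o(1)F_q$. Also $\mathsf e'=o(1)F_q$ by \eqref{eqe} and \eqref{FB}.

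\emph{Step 3: the waves.} Let $\mathsf w_q(t)=\sum|\xi|^2\int\alpha^2dx$, the sum being over the windows of level $q$. We have $|m_0|^2=|\xi|^2\alpha^2(1+\cos4\pi\theta)$. So \eqref{Wm}, Lemma \ref{l:profile}(ii) and \eqref{w2} give
\[
\|w_{q+1}\|_{L^2}^2=\mathsf w_q+o(1)\BB_q .
\]
Next we test \eqref{eqW} with $W^\sharp$. The operator $L_q*$ is symmetric and $L_q*W^\sharp=B_qW^\sharp$. By \eqref{vel} and \eqref{divC},
\[
\frac d{dt}\|w_{q+1}\|_{L^2}^2=2\sum\int\big(\widetilde B_qW\cdot D_qm\big)^\sharp dx+o(1)F_q .
\]
By \eqref{Wm}, Lemma \ref{l:profile}(ii) and the bounds on $V$ and $\NN$,
\[
|\widetilde B_qW-m_0|\lesssim a^{-7}\rho_q^{1/2},\qquad |D_qm-D_qm_0|\lesssim a^{-7}\rho_q^{1/2}\big(h_q/\sigma_q+1/\tau_q\big).
\]
In view of \eqref{alpha} and \eqref{w2}, we may replace the integrand by $(m_0\cdot D_qm_0)^\sharp$, with an error $\lesssim a^{-5}F_q$. Now $2m_0\cdot D_qm_0=|\xi|^2D_q(\alpha^2)(1+\cos4\pi\theta)$, and by Lemma \ref{l:profile}(ii) the oscillatory part contributes $\lesssim a^{-8}F_q$. Since $\dv u_q=0$, we conclude that
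\[
\frac d{dt}\|w_{q+1}\|_{L^2}^2=\mathsf w_q'+o(1)F_q .
\]

\emph{Step 4: computation of $\mathsf w_q$.} In a main window $\alpha^2\lesssim a^{-1}\rho_I$ and $|D_q(\alpha^2)|\lesssim a^{-1}\rho_I|\chi'|$. By \eqref{w2}, these windows contribute $o(1)\BB_q$ to $\mathsf w_q$ and $o(1)F_q$ to $\mathsf w_q'$. By \eqref{defA}, the reservoir windows contribute
\[
\delta_{q+1}\sum\int\chi^2+F_q\int_0^\infty H(t')g_q(t-t')\,dt',\qquad H(t')=\frac1{n_q}\sum\int\zeta(y)\chi^2(y+t')\,dy .
\]
The first term is constant and equals $(\frac12+o(1))\BB_q$. By the definition of $\chi$ and $\zeta$, for $t'\ge0$ we have
\[
H(t')=\frac1{n_q}\sum_{i=1}^{n_q}H_0\Big(t'-\frac{i\ell_q}{n_q}\Big).
\]
Here $H_0$ is nonincreasing, equals $1$ on $(-\infty,0]$ and $0$ on $[2\sigma_q,\infty)$, and $\|H_0''\|_{L^1}\lesssim1/\sigma_q$. Comparing this Riemann sum with the corresponding integral, we get
\[
\big\|H'+\ell_q^{-1}\mathbf 1_{[0,\ell_q]}\big\|_{L^1}\lesssim\frac{\ell_q}{n_q\sigma_q}+\frac{\sigma_q}{\ell_q}=o(1),
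\]
because $n_q\ge1/\tau_{q_0}\ge a^{2N}$ and $\ell_q\le a^P\sigma_q$. Also $H(0)=1$, and $H$ vanishes beyond $2\ell_q$. Hence $\mathsf w_q=(\frac12+b_q+o(1))\BB_q$ and $\mathsf w_q'=(g_q-\bar g_q+o(1))F_q$. Together with Steps 1--3, this proves \eqref{en2} and \eqref{en3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
We first choose the constants $g_q^0$, by induction on $q$. The number $\Xi_q^*(0)$ depends only on $v_*(0)$, $\bar q$ and $g_{q_0}^0,\dots,g_q^0$, and it is continuous in $g_q^0$. Suppose that $\Xi_q(0)\in[0.6,0.8]\,\BB_q$, which is true for $q=q_0$. We have $b_q(0)=g_q^0/2$ and $\BB_{q+1}=o(1)\BB_q$. By \eqref{en2}, $\Xi_q^*(0)$ is larger than $\BB_{q+1}$ when $g_q^0=0$, and negative when $g_q^0=1$. Let $g_q^0$ be the smallest value for which $\Xi_q^*(0)=0.7\,\BB_{q+1}$. By \eqref{en1} the induction continues. With this choice, $v(\cdot,0)$ is determined by $v_*(\cdot,0)$ and $\bar q$.

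We now prove by induction that
\begin{equation}\label{gap}
\Xi_q(t)\in[0.6,0.8]\,\BB_q\qquad\text{for all }t\in[0,\tau_{q_0}].
\end{equation}
For $q=q_0$ this holds because $\Xi_{q_0}(0)=0.7\,\BB_{q_0}$ and $\frac d{dt}\Xi_{q_0}=o(1)F_{q_0}$. Assume \eqref{gap} for $q$, and suppose that at some time $\Xi_q^*$ is at an endpoint of $[0.65,0.75]\,\BB_{q+1}$. At that time \eqref{en2} gives $0.1+o(1)\le b_q\le0.3+o(1)$. By \eqref{bath},
\[
0.1+o(1)\le\bar g_q\le\sqrt{0.6}+o(1).
\]
At the lower endpoint $g_q=0$, so $\frac d{dt}\Xi_q^*>0$ by \eqref{en3}. At the upper endpoint $g_q=1$, so $\frac d{dt}\Xi_q^*<0$. Hence $\Xi_q^*$ never leaves this interval, and \eqref{en1} gives \eqref{gap} for $q+1$.

In particular $0\le\mathsf e-\|v\|_{L^2}^2\le\BB_{\bar q+1}\le\delta_{\bar q+2}$. By \eqref{eqe}, this implies \eqref{m3}. The other claims are contained in Corollary \ref{c:exist}.
\end{proof}

\appendix

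\section{The energy equality}\label{a:rigid}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
Let $v_\ell$ be a standard mollification of $v$ in space. Testing the mollified equation with $v_\ell$ shows that the total energy of $v_\ell$ changes on $[0,t]$ by
\[
\int_0^t\int\big((v\otimes v)_\ell-v_\ell\otimes v_\ell\big):\nabla v_\ell\,dx\,dt' .
\]
Let $\omega_\ell(t)=\sup_{|y|\le\ell}\|v(\cdot+y,t)-v(\cdot,t)\|_{L^2}$. By \cite{CET}, the commutator has $L^1$ norm at most $C\omega_\ell^2$. Also $\|\nabla v_\ell\|_0\le C\ell^{\beta-1}$. So the change is at most $C\ell^{\beta-1}\int_0^T\omega_\ell^2$.

If $\beta>1/3$, this tends to zero because $\omega_\ell\le C\ell^\beta$. In general $\omega_\ell^2\le C\sum_k\min\{1,\ell|k|\}^2|\hat v_k|^2$. Since $v\in L^2_tH^\gamma$ and $\gamma<1$, dominated convergence gives $\ell^{-2\gamma}\int_0^T\omega_\ell^2\to0$. So the change also tends to zero if $\beta+2\gamma\ge1$. As the total energy of $v_\ell$ converges to $e_{tot}$ at every time, the theorem follows.
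\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, \emph{Ann. of Math.} 196 (2022).

\bibitem{AC} D. Albritton and M. Colombo, Non-uniqueness of Leray solutions to the hypodissipative Navier--Stokes equations in two dimensions, arXiv:2209.08713.

\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr. and V. Vicol, Onsager's conjecture for admissible weak solutions, \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem{BMNV} T. Buckmaster, N. Masmoudi, M. Novack and V. Vicol, \emph{Intermittent convex integration for the 3D Euler equations}, Annals of Mathematics Studies 217, 2023.

\bibitem{BHP} A. Bulut, M. K. Huynh and S. Palasek, Epochs of regularity for wild H\"older-continuous solutions of the hypodissipative Navier--Stokes system, arXiv:2201.05600.

\bibitem{CIJP} M. Cadiot, A. Ionescu, H. Jia and S. Palasek, On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier--Stokes equations, II, arXiv:2611.27984.

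\bibitem{CL} A. Cheskidov and X. Luo, Sharp nonuniqueness for the Navier--Stokes equations, \emph{Invent. Math.} 229 (2022).

\bibitem{CDD} M. Colombo, C. De Lellis and L. De Rosa, Ill-posedness of Leray solutions for the hypodissipative Navier--Stokes equations, \emph{Comm. Math. Phys.} 362 (2018).

\bibitem{CD} M. Colombo and L. De Rosa, Regularity in time of H\"older solutions of Euler and hypodissipative Navier--Stokes equations, arXiv:1811.12870.

\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013).

\bibitem{DR} L. De Rosa, Infinitely many Leray--Hopf solutions for the fractional Navier--Stokes equations, \emph{Comm. Partial Differential Equations} 44 (2019), arXiv:1801.10235.

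\bibitem{DH} L. De Rosa and S. Haffter, Dimension of the singular set of wild H\"older solutions of the incompressible Euler equations, \emph{Nonlinearity} 35 (2022).

\bibitem{GR} V. Giri and R.-O. Radu, The Onsager conjecture in 2D: a Newton--Nash iteration, \emph{Invent. Math.} 238 (2024).

\bibitem{Go} M. Gorini, $L^2$-density of wild initial data for the hypodissipative Navier--Stokes equations, \emph{J. Funct. Anal.} 284 (2023).

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.

\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang, Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation, preprint, 2025.

\bibitem{Is} P. Isett, A proof of Onsager's conjecture, \emph{Ann. of Math.} 188 (2018).

\bibitem{Ka} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} 16 (1978).

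\bibitem{KMS} C. Khor, C. Miao and X. Su, Nonuniqueness of Leray--Hopf solutions to the forced fractional Navier--Stokes equations in three dimensions, up to the J. L. Lions exponent, arXiv:2306.06358.

\bibitem{MB} A. Majda and A. Bertozzi, \emph{Vorticity and incompressible flow}, Cambridge University Press, 2002.

\bibitem{NV} M. Novack and V. Vicol, An intermittent Onsager theorem, \emph{Invent. Math.} 233 (2023), arXiv:2203.13115.

\end{thebibliography}

\end{document}
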